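\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\Op}{\mathcal{O}}

\allowdisplaybreaks

\begin{document}

\title{Scattering and blow-up for the 2D quadratic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We consider the quadratic Schr\"odinger equation in dimension $2$,
\[ i\partial_t u+\Delta u=\lambda u^2+\mu \overline{u}^2, \]
whose small localized solutions were known to exist almost globally. We show that their long-time dynamics is governed by an ordinary differential equation for the mean of $u$, in the variable $\log t$. For the nonlinearity $u^2$ and small data $zg$ with $\int g=1$, the solution is global and scatters whenever $z\in\C$ lies outside a thin cusp around the negative axis. If $g$ is real, every small circle $|z|=\varepsilon$ also carries a solution that blows up, and the shortest lifespan on the circle is $e^{8\pi/\varepsilon}$ up to a power of $\varepsilon$. For the nonlinearity $\overline{u}^2$, the linear decay estimate fails for generic small data. The main tool is a singular space-time resonance identity, used outside a shrinking neighborhood of the resonant point.
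\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the Cauchy problem
\begin{equation}\label{NLS}
\left\{\begin{array}{l} i\partial_t u+\Delta u=\lambda u^2+\mu\overline{u}^2,\\ u(t=0)=u_0,\end{array}\right.
\end{equation}
where $u:[0,T)\times\R^2\to\C$ and $\lambda,\mu\in\C$. Such quadratic terms appear when a nonlinear Schr\"odinger equation is expanded around a non-zero equilibrium, see \cite{GNT}. Equation \eqref{NLS} is also a basic model for scattering at the critical rate without gauge invariance: free solutions decay like $t^{-1}$, so the $L^2$ norm of the nonlinearity just fails to be integrable in time.

\paragraph{Small solutions of quadratic Schr\"odinger equations} In dimension $3$, small localized solutions of \eqref{NLS} are global and scatter, by Hayashi and Naumkin \cite{HN3d} and by Germain, Masmoudi and Shatah \cite{GMS3d}. In dimension $2$, global results for the Cauchy problem were obtained for nonlinearities containing derivatives, by Cohn \cite{Cohn}, Hayashi and Naumkin \cite{HN2d}, Delort \cite{Delort}, and Germain, Masmoudi and Shatah \cite{GMS2d}. The derivatives weaken the interactions at frequency zero. In the opposite direction, the nonlinearity $|u|^2$ rules out free asymptotics \cite{Shimomura} and produces blow-up from small data \cite{IW}. The blow-up proof uses the sign of $|u|^2$, which has no counterpart in \eqref{NLS}.

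For \eqref{NLS} itself, global solutions were constructed from final states whose Fourier transform vanishes at the origin \cite{MTT,HNST}. The best result we know for the Cauchy problem is due to Liu \cite{Liu}, who recently proved almost global existence for small data in a weighted $H^2$ space. To our knowledge, it was not known whether these solutions are global. For cubic analogues in dimension $1$, Hayashi and Naumkin \cite{HNlog} found global solutions with an additional logarithmic decay near the origin; this is the closest precedent for part (i) of theorem \ref{theo1} below. On the torus, the nonlinearity $u^2$ was studied in \cite{JLT,Jaquette}.

We answer the question for $u^2$, and we identify the equation that drives small solutions for all $\lambda,\mu$. We work in the framework of space-time resonances \cite{GMS3d,GMS2d,GNT}, starting from the idea used by Anjolras \cite{Anjolras} for the modified Zakharov-Kuznetsov equation: a non-resonance identity with singular coefficients is still usable if one removes a time-dependent neighborhood of the singularity and treats that neighborhood directly. For quadratic Schr\"odinger equations, the relevant scale $|\xi|\sim t^{-1/2}$ already appears in \cite{GMS2d}.

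\paragraph{} We take data in the space $\Sigma$ defined by the norm $\|f\|_\Sigma=\|f\|_{H^2}+\||x|^2f\|_{L^2}$, and we write $T^*(u_0)\in(0,\infty]$ for the lifespan. Set
\begin{equation}\label{variables}
s=\log(1+t),\quad y=\frac{x}{\sqrt{1+t}},\quad E(y)=e^{i|y|^2/4},\quad u(t,x)=\frac{E(y)}{4\pi i(1+t)}\,w(s,y).
\end{equation}
With $\lambda'=\frac{\lambda}{4\pi i}$ and $\mu'=\frac{\mu}{4\pi i}$, equation \eqref{NLS} becomes
\begin{equation}\label{eqw}
Lw=\lambda' Ew^2+\mu' E^{-3}\overline{w}^2,\qquad L=iD+\Delta,\quad D=\partial_s+\tfrac12\, y\cdot\nabla .
\end{equation}
We will see that the mean $a(s)=\int u(t,x)\,dx$ is an approximate solution of
\begin{equation}\label{ODE}
A'=q(A),\qquad q(A):=\frac{\mu\overline{A}^2-\lambda A^2}{8\pi}.
\end{equation}

The first theorem concerns the nonlinearity $u^2$.

\begin{Theo}\label{theo1}
Let $(\lambda,\mu)=(1,0)$, and let $g\in\Sigma$ satisfy $\int g=1$. There exist $\varepsilon_0,C>0$, depending only on an upper bound for $\|g\|_\Sigma$, with the following properties. For $z\in\C$ with $0<|z|\le\varepsilon_0$, let $u$ be the solution with data $zg$, and set $\zeta=8\pi/z$ and $d=\operatorname{dist}(\zeta,(-\infty,0])$.
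\begin{enumerate}[label=(\roman*)]
\item If $d\geq C\log|\zeta|$, then $T^*(zg)=\infty$ and $\|u(t)\|_{L^\infty}\le Cd^{-1}(1+t)^{-1}$. There is $u_+\in L^2$ such that, as $t\to\infty$,
\[ \|u(t)-e^{it\Delta}u_+\|_{L^2}=O\big(t^{-1/2}(\log t)^{-2}\big). \]
Moreover, uniformly for $|x|\le\sqrt t$,
\[ u(t,x)=\frac{-2i\,e^{i|x|^2/4t}}{t\log t}\Big(1+O\Big(\frac{\log\log t}{\log t}\Big)\Big). \]
\item For every such $z$, one has $T^*(zg)\geq |z|^C e^{8\pi/|z|}$.
\item If $g$ is real-valued, then for every $\varepsilon\in(0,\varepsilon_0]$ there is $z$ with $|z|=\varepsilon$ such that
\[ T^*(zg)\le \varepsilon^{-5}e^{8\pi/\varepsilon}. \]
The corresponding solution blows up in $L^\infty$ at time $T^*(zg)$.
\end{enumerate}
\end{Theo}

For general coefficients, write $q(e^{i\theta})=(P(\theta)+i\Theta(\theta))e^{i\theta}$ with $P,\Theta$ real. We call an angle $\theta_0$ \emph{attracting} if $\Theta(\theta_0)=0$ and $\Theta'(\theta_0)<0$.

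\begin{Theo}\label{theo2}
Let $\lambda,\mu\in\C$ and $g\in\Sigma$. Let $A$ be the solution of \eqref{ODE} with $A(0)=\int g$, on its maximal interval $[0,\tau^*)$. Let $u$ be the solution of \eqref{NLS} with data $\varepsilon g$, $\varepsilon>0$.
\begin{enumerate}[label=(\roman*)]
\item One has $\liminf_{\varepsilon\to0}\varepsilon\log T^*(\varepsilon g)\geq\tau^*$.
\item Suppose that $\int g\neq0$ and that, as $\tau\to\tau^*$, $\arg A(\tau)$ tends to an attracting angle $\theta_0$ with $P(\theta_0)<0$. Then for small $\varepsilon$ the solution is global, $\|u(t)\|_{L^\infty}\le C\varepsilon(1+t)^{-1}$, and $e^{-it\Delta}u(t)$ converges in $L^2$.
\item Suppose the same with $P(\theta_0)>0$. Then $\tau^*<\infty$. There are a constant $c>0$ and, for small $\varepsilon$, times $t_\varepsilon<T^*(\varepsilon g)$ such that
\[ \varepsilon\log t_\varepsilon\to\tau^*\quad\text{and}\quad (1+t_\varepsilon)\|u(t_\varepsilon)\|_{L^\infty}\geq c. \]
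\end{enumerate}
For $\int g$ outside finitely many closed half-lines issued from $0$, the hypothesis of (ii) holds if $|\lambda|>3|\mu|$, and that of (iii) holds if $|\lambda|<|\mu|$. For $(\lambda,\mu)=(0,1)$, (iii) applies as soon as $(\int g)^3\notin(-\infty,0]$.
\end{Theo}

\begin{Rem}
\begin{itemize}
\item On the circle $|z|=\varepsilon$, theorem \ref{theo1}(i) excludes only an arc of angle $O(\varepsilon\log\frac1\varepsilon)$ around $-\varepsilon$. By (iii), such an exception is necessary, already for a Gaussian $g$. Thus small data global existence is false for $u^2$, and (ii) is sharp, including the constant $8\pi$.
\item We do not determine the fate of each datum in the excluded arc, and we prove (iii) only for real $g$. When $\mu\neq0$ we do not prove blow-up. Theorem \ref{theo2}(iii) says only that the scale-invariant quantity $t\|u(t)\|_{L^\infty}$ reaches a size independent of $\varepsilon$.
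\end{itemize}
\end{Rem}

\paragraph{Outline of the article and main steps of the proof} Section \ref{sec-kernel} contains the estimates for the linear flow, and section \ref{sec-multi} those for products and Fresnel integrals. In section \ref{sec-apriori} we state the a priori estimate, proposition \ref{prop-apriori}, and deduce from it everything except theorem \ref{theo1}(iii). That part is proved independently in section \ref{sec-lifespan}. The a priori estimate is proved in section \ref{sec-weighted}.

Let us describe the mechanism for $u^2$. The Fourier transform of the profile $e^{-it\Delta}u$ evolves through an oscillatory integral with phase $\varphi=|\xi|^2-|\eta|^2-|\xi-\eta|^2$, and
\begin{equation}\label{singular}
1=\frac{2}{|\xi|^2}\,\varphi+\frac{\nabla_\eta\varphi}{4|\xi|^2}\cdot\nabla_\eta\varphi .
\end{equation}
In the manner of \cite{Anjolras}, we use this singular identity only for $|\xi|\gtrsim t^{-1/2}$, which corresponds to $|y|\gtrsim1$. Two further ingredients are needed.

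First, in \cite{Anjolras} the symbol vanishes at the singular points, and the removed region gives a term that is integrable in time. Here nothing vanishes, and the removed region contributes an amount $|a|^2$ per unit of $s$. This contribution produces \eqref{ODE}. It does not accumulate in the weighted norm, because the flow of $L$ contracts $\dot H^\sigma$ exponentially when $\sigma>1$. Such a spectral gap in self-similar variables is familiar for parabolic equations \cite{BKL}.

Second, to use the gap we must control more than one derivative in $y$, that is, more than one weight on the profile. We therefore carry out the integrations by parts in physical space, as a parametrix applied after mollification at the scale $1/|y|$. Its leading term is the correction known from the final state problem \cite{MTT,HNST}. Two applications of the parametrix close an $H^2$ estimate.

For the blow-up, we use that the equation with $u^2$ becomes, in imaginary time, the heat equation with the critical exponent of Fujita \cite{Fujita}. Complex time for this equation goes back to Masuda \cite{Masuda}, and Fiedler and Stuke \cite{FS} used it to obtain Schr\"odinger blow-up on an interval. We transfer the blow-up through the Taylor coefficients in $z$ and a harmonic measure estimate.

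\section{Kernel estimate}\label{sec-kernel}

Implicit constants may depend on $\lambda,\mu$, and on integer indices that take finitely many values. We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm and $\jy=(1+|y|^2)^{1/2}$.

We first recall the local theory. One has $\Sigma\subset L^1\cap L^\infty$ and $\||x|\nabla f\|_2\lesssim\|f\|_\Sigma$. The group $e^{it\Delta}$ and multiplication by $E^{\pm1}$ act boundedly on $\Sigma$, and
\[ \|f_1f_2\|_Z\lesssim\|f_1\|_\infty\|f_2\|_Z+\|f_2\|_\infty\|f_1\|_Z,\qquad Z=\Sigma\text{ or }H^2 . \]
The usual fixed point argument gives a unique maximal solution of \eqref{NLS} in the algebra
\[ \mathcal C(I):=C(I;\Sigma)\cap C^1(I;L^2),\qquad I=[0,T^*). \]
By Gronwall's lemma, $\|u(t)\|_\infty$ is unbounded on $[0,T^*)$ if $T^*<\infty$. The lifespan is lower semicontinuous, and the solution depends continuously on the data. When $\mu=0$ this dependence is holomorphic, since the Picard iterates are polynomials in $u_0$.

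We set $S^*=\log(1+T^*)$, so that $w\in\mathcal C([0,S^*))$. Equation \eqref{eqw} comes from the identity
\begin{equation}\label{conj}
(i\partial_t+\Delta_x)\frac{E(y)v(s,y)}{1+t}=\frac{E(y)\,(Lv)(s,y)}{(1+t)^2}.
\end{equation}
Define
\[ \|f\|_Y=\|f\|_{\dot H^{3/2}}+\|f\|_{\dot H^2}\lesssim\|f\|_{H^2}. \]

\begin{Lem}\label{lem-linear}
Let $v\in\mathcal C([0,S])$, and suppose that $F=Lv$ is bounded in $H^2$. For $0\le s\le S$,
\begin{align*}
\|v(s)\|_\infty&\lesssim\|v(0)\|_{H^2}+\int_0^s\|F(s')\|_{H^2}\,ds',\\
\|v(s)\|_Y&\le e^{-s/4}\|v(0)\|_Y+\int_0^se^{-(s-s')/4}\|F(s')\|_Y\,ds'.
\end{align*}
\end{Lem}

\begin{proof}
The function $V(\tau,\xi)=v(\log\tau,\sqrt\tau\xi)$ solves $i\partial_\tau V+\tau^{-2}\Delta V=\tau^{-1}F(\log\tau,\sqrt\tau\xi)$. Duhamel's formula for this equation reads
\[ v(s)=U(s)v(0)-i\int_0^sU(s-s')F(s')\,ds',\qquad U(s)f(y)=\big(e^{i(1-e^{-s})\Delta}f\big)(e^{-s/2}y). \]
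Sobolev's embedding gives $\|U(s)f\|_\infty\lesssim\|f\|_{H^2}$. By scaling, $\|U(s)f\|_{\dot H^\sigma}=e^{-(\sigma-1)s/2}\|f\|_{\dot H^\sigma}$.
\end{proof}

\section{Multilinear estimates and Fresnel integrals}\label{sec-multi}

Amplitudes will be measured in the norm
\[ \|G\|_X=\|\jy^{-2}G\|_2+\|\jy^{-1}\nabla G\|_2+\|\nabla^2G\|_2 . \]
Constants belong to $X$. For $\ell\geq0$, Leibniz's rule gives
\begin{equation}\label{equiv}
\|G\|_X\lesssim\|\jy^\ell G\|_X\simeq\sum_{j=0}^2\|\jy^{\ell+j-2}\nabla^jG\|_2 .
\end{equation}

\begin{Lem}\label{lem-X}
The following estimates hold, for $G\in H^2$ in the first one and $k\in\Z$ in the last one:
\begin{align}
\|G-G(0)\|_X&\lesssim\|G\|_Y,\label{X1}\\
\|G_1G_2\|_X&\lesssim\|G_1\|_\infty\|G_2\|_X+\|G_2\|_\infty\|G_1\|_X,\label{X2}\\
\sup_{|y|\le1}|G|+\|\jy^{-2}G\|_{H^2}+\|E^k\jy^{-4}G\|_{H^2}&\lesssim\|G\|_X.\label{X3}
\end{align}
\end{Lem}

\begin{proof}
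The inequalities of Sobolev and Morrey give $\|\nabla G\|_4\lesssim\|G\|_Y$ and $|G(y)-G(0)|\lesssim|y|^{1/2}\|G\|_Y$. Since $\jy^{-1}\in L^4$ and $\jy^{-3/2}\in L^2$, \eqref{X1} follows. In \eqref{X2}, the only term that is not immediate is $\||\nabla G_1||\nabla G_2|\|_2$. It is handled by the Gagliardo-Nirenberg inequality $\|\nabla G\|_4^2\lesssim\|G\|_\infty\|\nabla^2G\|_2$. Finally, \eqref{X3} follows from Sobolev's embedding and $|\nabla^jE^k|\lesssim\jy^j$.
\end{proof}

Fix a smooth radial function $\chi$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\geq2$.

\begin{Lem}\label{lem-fresnel}
Let $k\in\Z\setminus\{0\}$ and $G_1,G_2\in X$. The limit
\[ I_k(G_1G_2)=\lim_{r\to\infty}\int E^kG_1G_2\,\chi(y/r)\,dy \]
exists, and
\[ |I_k(G_1G_2)|\lesssim\|G_1\|_X\|G_2\|_X,\qquad I_k(1)=\frac{4\pi i}{k}. \]
In particular $|I_k(G)|\lesssim\|G\|_X$.
\end{Lem}

\begin{proof}
Split the integral with $\chi$ and $1-\chi$. In the second part, integrate by parts twice using $E^k=\frac{2}{ik|y|^2}\,y\cdot\nabla E^k$. Uniformly in $r\geq1$, the resulting integrands are bounded by a constant times
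\[ \sum_{j_1+j_2\le2}\jy^{j_1-2}|\nabla^{j_1}G_1|\;\jy^{j_2-2}|\nabla^{j_2}G_2| . \]
Cauchy-Schwarz and dominated convergence give the limit and the bound. Lastly,
\[ \int E^k\chi(y/r)\,dy=\frac{4\pi i}{k}\big(e^{i\Delta/(kr^2)}\chi\big)(0)\longrightarrow\frac{4\pi i}{k}. \qedhere \]
\end{proof}

\section{A priori estimate}\label{sec-apriori}

\subsection{Statement of the a priori estimate}

Let $u_0\in\Sigma$. For $s<S^*$, define in terms of the mean $a$
\[ \Lambda(s)=\|u_0\|_\Sigma+\int_0^s|a(s')|^2ds',\qquad m(s)=e^{-s/5}\|u_0\|_\Sigma+\int_0^se^{-(s-s')/5}|a(s')|^2ds'. \]

\begin{Prop}\label{prop-apriori}
There exist $\delta_0,C_0>0$, depending only on $\lambda,\mu$, such that at every $s<S^*$ with $\Lambda(s)\le\delta_0$,
\begin{align}
\|w(s)\|_\infty+|a|&\le C_0\Lambda,\label{AP1}\\
\sup_{|y|\le1}|w(s,y)-a|&\le C_0(m+|a|^2),\label{AP2}\\
|a'-q(a)|&\le C_0(m+|a|)(m+|a|^2).\label{AP3}
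\end{align}
If $\Lambda\le\delta_0$ on all of $[0,S^*)$, then $S^*=\infty$, and there is $u_+\in L^2$ such that
\begin{equation}\label{AP4}
\|u(t)-e^{it\Delta}u_+\|_2\le C_0(1+t)^{-1/2}\sup_{s'\geq s}\big(m(s')+|a(s')|^2\big).
\end{equation}
\end{Prop}

\begin{Rem}
By \eqref{AP1}, $\Lambda'\le C_0^2\Lambda^2$ as long as $\Lambda\le\delta_0$. Hence $T^*(u_0)\geq\exp(c/\|u_0\|_\Sigma)$ for all small $u_0\in\Sigma$, whatever their mean.
\end{Rem}

In the rest of this section we assume proposition \ref{prop-apriori}.

\subsection{Preliminary estimates}

When the mean is comparable to the size of the data, $m$ can be eliminated.

\begin{Lem}\label{lem-scalar}
Let $K\geq1$. There exist $\delta_1\in(0,\delta_0]$ and $C_1>0$ such that, if $0<\|u_0\|_\Sigma\le K|a(0)|$, then at every $s<S^*$ with $\Lambda(s)\le\delta_1$ one has $a(s)\neq0$ and
\[ m\le C_1|a|\big(e^{-s/10}+|a|\big),\qquad |a'-q(a)|\le C_1|a|^2\big(e^{-s/10}+|a|\big). \]
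\end{Lem}

\begin{proof}
Consider the largest interval starting at $0$ on which $\Lambda\le\delta_1$ and $m\le2K|a|$. On it $a\neq0$, because $m>0$. By \eqref{AP1} and \eqref{AP3}, we have $|a'|\le C(K)|a|^2\le|a|/20$ there if $\delta_1$ is small. Hence $|a(s')|\le e^{(s-s')/20}|a(s)|$ for $s'\le s$, and the definition of $m$ gives
\[ m(s)\le Ke^{-s/10}|a(s)|+10|a(s)|^2 . \]
This is less than $2K|a(s)|$ if $10C_0\delta_1<1$. So the condition $m\le2K|a|$ persists as long as $\Lambda\le\delta_1$, and the first estimate holds. The second one follows from \eqref{AP3}.
\end{proof}

\subsection{Proof of theorem \ref{theo1}(i) and (ii)}

Here $a(0)=z$ and $q(a)=-a^2/8\pi$. We apply lemma \ref{lem-scalar} with $K\geq\|g\|_\Sigma$, and constants may depend on $K$. As long as $\Lambda\le\delta_1$, the function $b=8\pi/a$ satisfies
\begin{equation}\label{eqb}
b(0)=\zeta,\qquad |b'-1|\lesssim e^{-s/10}+|b|^{-1}.
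\end{equation}
Let $r(s)=|\zeta+s|$. Let $J$ be a closed interval starting at $0$, possibly unbounded, on which $r\geq d_0$, where $d_0\geq C\log|\zeta|$ and $C$ is large. Note that $d_0\le|\zeta|$. We claim that on $J\cap[0,S^*)$,
\begin{equation}\label{boot}
\Lambda\le\delta_1,\qquad |b-\zeta-s|\le r/2 .
\end{equation}

Both inequalities are strict at $s=0$. Suppose they hold on $[0,s]$. Then $|a|\le16\pi/r$ there. Since $r(s')\geq\max(d_0,|s'+\operatorname{Re}\zeta|)$, we get
\[ \Lambda(s)\lesssim|z|+\int_0^sr^{-2}\lesssim d_0^{-1}. \]
By \eqref{eqb}, and since $|\zeta|+s\le2|\zeta|+r(s)$,
\begin{equation}\label{basymp}
|b(s)-\zeta-s|\lesssim1+\int_0^sr^{-1}\lesssim\log(|\zeta|+s)\lesssim\log|\zeta|+\log r(s).
\end{equation}
For $C$ large, these bounds improve \eqref{boot} by a factor $2$. The claim follows by continuity. The last assertion of proposition \ref{prop-apriori} then shows that $J\subset[0,S^*)$.

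Taking $d_0=C\log|\zeta|$ and $J=[0,|\zeta|-d_0]$ gives (ii), after enlarging $C$. Under the hypothesis of (i), take $d_0=d$ and $J=[0,\infty)$. The solution is global, and the $L^\infty$ bound follows from \eqref{AP1}. As $s\to\infty$, \eqref{basymp} and lemma \ref{lem-scalar} give
\[ a(s)=\frac{8\pi}{s+O(\log s)},\qquad m(s)=O(s^{-2}). \]
The two asymptotic formulas now follow from \eqref{AP4}, \eqref{AP2} and \eqref{variables}. \qed

\subsection{Proof of theorem \ref{theo2}}

\paragraph{Part (i)} Fix $\tau_1\in(0,\tau^*)$, and set $s_1=\tau_1/\varepsilon$ and $M=1+\max_{[0,\tau_1]}|A|$. Constants may depend on $g$ and $\tau_1$. As long as $s\le s_1$ and $|a|\le M\varepsilon$, we have $\Lambda\lesssim\varepsilon$ and $m\lesssim\varepsilon e^{-s/5}+\varepsilon^2$. By \eqref{AP3},
\[ |a'-q(a)|\lesssim\varepsilon^2(e^{-s/5}+\varepsilon). \]
The integral of the right-hand side over $[0,s_1]$ is $O(\varepsilon^2)$, and $q$ has Lipschitz constant $O(\varepsilon)$ on the disc of radius $M\varepsilon$. Gronwall's lemma gives
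\begin{equation}\label{shadow}
|a(s)-\varepsilon A(\varepsilon s)|\lesssim\varepsilon^2 .
\end{equation}
For small $\varepsilon$ this improves $|a|\le M\varepsilon$. Hence $S^*>s_1$, $\Lambda(s_1)\lesssim\varepsilon$, and \eqref{shadow} holds on $[0,s_1]$. This proves (i).

\paragraph{Parts (ii) and (iii)} Let $P_0=P(\theta_0)$. Choose $\beta>0$ so small that $|P-P_0|\le|P_0|/4$ on $[\theta_0-\beta,\theta_0+\beta]$ and $\Theta(\theta_0-\beta)>0>\Theta(\theta_0+\beta)$. Choose $\tau_1$ with $|\arg A(\tau_1)-\theta_0|<\beta$. By \eqref{shadow}, $\theta=\arg a$ satisfies the same inequality at $s_1$ when $\varepsilon$ is small. While $\Lambda\le\delta_1$, lemma \ref{lem-scalar} gives
\[ \theta'=|a|\big(\Theta(\theta)+e_1\big),\qquad |a|'=|a|^2\big(P(\theta)+e_2\big),\qquad |e_j|\le C_1\big(e^{-s/10}+|a|\big). \]
Fix a small $c_1>0$, independent of $\tau_1$ and $\varepsilon$. For $s\geq s_1$, and as long as $|a|\le c_1$ and $\Lambda\le\delta_1$, the errors $e_j$ are smaller than $|P_0|/4$ and than $|\Theta(\theta_0\pm\beta)|$. So $\theta$ stays within $\beta$ of $\theta_0$, and
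\[ \big|\,|a|'-P_0|a|^2\big|\le\tfrac12|P_0||a|^2 . \]
In particular $|a|$ is monotone, and
\[ \Lambda(s)\le\Lambda(s_1)+\frac{2}{|P_0|}\max\big(|a(s_1)|,|a(s)|\big). \]
For $c_1$ and $\varepsilon$ small this is at most $\delta_1/2$. So the solution exists, and these estimates hold, until $|a|$ reaches $c_1$.

If $P_0<0$, then $|a|$ decreases and $\Lambda\lesssim\varepsilon$ for all times. Proposition \ref{prop-apriori} gives (ii).

If $P_0>0$, then $(1/|A|)'\to-P_0$, so $\tau^*<\infty$ and $|A|\to\infty$. Likewise $|a|$ reaches $c_1$ at a first time $s_2$, with
\[ \tau_1\le\varepsilon s_2\le\tau_1+\frac{2}{P_0|A(\tau_1)|}+o(1). \]
Since $\tau_1$ may be taken arbitrarily close to $\tau^*$, we get $\varepsilon s_2\to\tau^*$. By \eqref{AP2} and lemma \ref{lem-scalar}, $|w(s_2,0)|\geq c_1/2$ if $c_1$ is small. This is (iii), with $t_\varepsilon=e^{s_2}-1$.

\paragraph{The examples} In the time $\sigma=\int_0^\tau|A|$, equation \eqref{ODE} becomes
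\[ \frac{d}{d\sigma}\arg A=\Theta(\arg A),\qquad \frac{d}{d\sigma}\log|A|=P(\arg A), \]
so $\sigma\to\infty$ as $\tau\to\tau^*$. The function $\Theta$ has zeros, because $\Theta(\theta+\pi)=-\Theta(\theta)$. Set $p_1=-\operatorname{Re}(\lambda e^{i\theta})$ and $p_2=\operatorname{Re}(\mu e^{-3i\theta})$. Then
\[ 8\pi P=p_1+p_2,\qquad 8\pi\Theta'=p_1-3p_2 . \]
At a zero of $\Theta$, one has $|\lambda|^2-p_1^2=|\mu|^2-p_2^2\geq0$. If $|\lambda|>3|\mu|$, this gives $|p_1|>3|p_2|$, so $P\Theta'>0$. If $|\lambda|<|\mu|$, it gives $|p_1|<|p_2|$, so $P\Theta'<0$. In both cases the zeros are simple. Hence $\arg A$ converges to an attracting angle, unless it starts at one of the finitely many zeros where $\Theta'>0$. For $(\lambda,\mu)=(0,1)$, these are given by $e^{3i\theta}=-1$. \qed

\section{Lifespan estimate}\label{sec-lifespan}

We now prove theorem \ref{theo1}(iii). Throughout this section $(\lambda,\mu)=(1,0)$, and $g\in\Sigma$ is real with $\int g=1$. The first lemma is a quantitative form of Hayakawa's blow-up theorem \cite{Hayakawa}. The order of magnitude of the lifespan is in \cite{LeeNi}; we give a proof because we need the constant.

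\begin{Lem}\label{lem-heat}
Let $f\in C([0,\sigma_1];H^2)$ be a real mild solution of $\partial_\sigma f=\Delta f+f^2$ with $f(0)=\varepsilon g$. If $\varepsilon>0$ is small, then
\[ \log\sigma_1\le\frac{8\pi}{\varepsilon}+2\log\frac1\varepsilon+C . \]
\end{Lem}

\begin{proof}
Let $\Gamma_\sigma(x)=(4\pi\sigma)^{-1}e^{-|x|^2/4\sigma}$ and $N(\sigma)=8\pi\sigma\int f(\sigma)\Gamma_\sigma$. Duhamel's formula gives
\[ N(\sigma)=\varepsilon\int g\,e^{-|x|^2/8\sigma}dx+8\pi\sigma\int_0^\sigma\!\int f(\sigma')^2\,\Gamma_{2\sigma-\sigma'}\,dx\,d\sigma'. \]
For $0<\sigma'\le\sigma$,
\[ \int\frac{\Gamma_{\sigma'}^2}{\Gamma_{2\sigma-\sigma'}}\,dx=\frac{(2\sigma-\sigma')^2}{\sigma'(4\sigma-3\sigma')}\le\frac{\sigma}{\sigma'} . \]
By Cauchy-Schwarz, it follows that
\[ 8\pi\sigma\int f(\sigma')^2\,\Gamma_{2\sigma-\sigma'}\,dx\geq\frac{N(\sigma')^2}{8\pi\sigma'} . \]
Moreover $\int|g|\min(1,|x|^2/\sigma)\,dx\lesssim\sigma^{-1/2}\|g\|_\Sigma$. Set $\sigma_0=\varepsilon^{-2}$; we may assume $\sigma_1>\sigma_0$. On $[\sigma_0,\sigma_1]$,
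\[ N(\sigma)\geq Z(\sigma):=\varepsilon(1-C\varepsilon)+\frac1{8\pi}\int_{\sigma_0}^\sigma N(\sigma')^2\,\frac{d\sigma'}{\sigma'}>0 . \]
Thus $8\pi\sigma Z'\geq Z^2$, and so $\log(\sigma_1/\sigma_0)\le8\pi/Z(\sigma_0)\le8\pi/\varepsilon+C$.
\end{proof}

For $t\in\C$ with $\operatorname{Im}t\le0$, the operator $e^{it\Delta}$ is a contraction on $H^2$. Define on this half-plane
\begin{equation}\label{taylor}
u_1(t)=e^{it\Delta}g,\qquad u_n(t)=-it\int_0^1e^{it(1-r)\Delta}\sum_{j=1}^{n-1}u_j(rt)\,u_{n-j}(rt)\,dr .
\end{equation}
These $H^2$-valued functions are continuous on the closed half-plane and holomorphic inside. If $K_0$ is the algebra constant of $H^2$, induction gives $\|u_n(t)\|_{H^2}\le(K_0|t|)^{n-1}\|g\|_{H^2}^n$. So, for some $K\geq1$,
\begin{equation}\label{crude}
\|u_n(t)\|_{H^2}\le K^n|t|^{n-1}.
\end{equation}
Since $g$ is real, induction also shows that $u_n(-t)=\overline{u_n(t)}$ for real $t$, and that $u_n(-i\sigma)$ is real for $\sigma\geq0$.

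\begin{Lem}\label{lem-transfer}
Let $0<\varepsilon\le1\le T$, and suppose that $T^*(zg)>T$ whenever $|z|=\varepsilon$. Then there is $M<\infty$ such that, for all $n\geq1$ and $\sigma\geq0$,
\[ \|u_n(-i\sigma)\|_{H^2}\le M\varepsilon^{-n}\exp\Big(\frac{n\sigma}{T}\big(1+\log(KT)\big)\Big). \]
\end{Lem}

\begin{proof}
Write $u(t;z)$ for the solution with data $zg$. By continuous dependence,
\[ M=\sup\big\{\|u(t;z)\|_{H^2}:\ |z|=\varepsilon,\ 0\le t\le T\big\}<\infty . \]
By lower semicontinuity, $T^*(zg)$ attains its minimum $T_1$ on the disc $|z|\le\varepsilon$. Suppose $T_1\le T$. For $t<T_1$, the map $z\mapsto u(t;z)$ is holomorphic near the disc, so the maximum principle bounds its $H^2$ norm by $M$ on the disc. This contradicts the blow-up at time $T_1$. Hence $T_1>T$.

Identifying powers of $z$ in Duhamel's formula shows that the Taylor coefficients of $u(t;\cdot)$ at $0$ are the $u_n(t)$. Cauchy's inequalities and the symmetry $u_n(-t)=\overline{u_n(t)}$ give
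\[ \|u_n(t)\|_{H^2}\le M\varepsilon^{-n},\qquad -T\le t\le T . \]
We may assume $M\geq1$. For real $|t|>T$, \eqref{crude} then gives $\|u_n(t)\|_{H^2}\le M\varepsilon^{-n}(K|t|)^n$.

The logarithm of the norm of $u_n$ is bounded by the Poisson integral of its boundary values. To see this, apply the classical inequality to the bounded holomorphic functions $\langle u_n(t),\psi\rangle_{H^2}(t-i)^{-n}$, and note that $\log|t-i|$ equals its own Poisson integral in the lower half-plane. Thus, for $\sigma>0$,
\[ \log\frac{\|u_n(-i\sigma)\|_{H^2}}{M\varepsilon^{-n}}\le\frac n\pi\int_{|t|>T}\frac{\sigma\log(K|t|)}{\sigma^2+t^2}\,dt\le\frac{2n\sigma}{\pi T}\big(1+\log(KT)\big). \qedhere \]
\end{proof}

\begin{proof}[Proof of theorem \ref{theo1}(iii)]
Let $T=\varepsilon^{-5}e^{8\pi/\varepsilon}$, and suppose that $T^*(zg)>T$ for all $|z|=\varepsilon$. Set $\sigma_1=\varepsilon^2T$. For small $\varepsilon$, lemma \ref{lem-transfer} gives
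\[ \|u_n(-i\sigma)\|_{H^2}\le M\varepsilon^{-n}e^{30n\varepsilon},\qquad 0\le\sigma\le\sigma_1 . \]
With $\varepsilon'=\varepsilon e^{-31\varepsilon}$, the series
\[ f(\sigma)=-\sum_{n\geq1}(-\varepsilon')^nu_n(-i\sigma) \]
therefore converges normally in $C([0,\sigma_1];H^2)$. By \eqref{taylor}, its sum is a real mild solution of $\partial_\sigma f=\Delta f+f^2$ with $f(0)=\varepsilon'g$. Since $1/\varepsilon'=1/\varepsilon+O(1)$, lemma \ref{lem-heat} yields
\[ \frac{8\pi}\varepsilon+3\log\frac1\varepsilon=\log\sigma_1\le\frac{8\pi}\varepsilon+2\log\frac1\varepsilon+C . \]
This is false for small $\varepsilon$.
\end{proof}

\section{Weighted estimate}\label{sec-weighted}

It remains to prove proposition \ref{prop-apriori}. We will subtract the non-resonant oscillations from $w$ and estimate the remainder in $Y$.

\subsection{Space-time resonances analysis}

The phases associated with $u^2$ and $\overline u^2$ are $\varphi_\pm=|\xi|^2\mp(|\eta|^2+|\xi-\eta|^2)$. They satisfy
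\[ \varphi_+=\tfrac12|\xi|^2-\tfrac18|\nabla_\eta\varphi_+|^2,\qquad \varphi_-=\tfrac32|\xi|^2+\tfrac18|\nabla_\eta\varphi_-|^2 . \]
So the only space-time resonance is $\xi=\eta=0$, and the first relation is \eqref{singular}. We use the physical space form of these relations.

\begin{Lem}\label{lem-identity}
For $n\in\Z$ and $c_n=n(n+1)/4$,
\[ L(E^nB)=E^n\big(-c_n|y|^2B+\mathcal T_nB\big),\qquad \mathcal T_nB=in(y\cdot\nabla B+B)+iDB+\Delta B . \]
\end{Lem}

\begin{proof}
Use $\nabla E^n=\frac{in}2yE^n$, $iDE^n=-\frac n4|y|^2E^n$ and $\Delta E^n=(in-\frac{n^2}4|y|^2)E^n$.
\end{proof}

The terms of \eqref{eqw} have $n=1$ and $n=-3$. The values $c_1=\frac12$ and $c_{-3}=\frac32$ are the coefficients of $|\xi|^2$ above. Division by $c_n|y|^2$ is possible for $n\neq0,-1$, and is singular at $y=0$. We perform it only for $|y|\geq1$, that is, for $|x|/(1+t)\geq(1+t)^{-1/2}$.

\subsection{Generic estimates}

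\begin{Prop}\label{prop-param}
Let $n\in\Z\setminus\{0,-1\}$. There is a linear operator $K_n$, acting on functions of $y$, such that for $\ell\in\{0,2\}$ and $p\in\{2,\infty\}$,
\begin{gather}
\|\jy^{\ell+2}K_nG\|_p\lesssim\|\jy^\ell G\|_p,\qquad \|\jy^{\ell+2}K_nG\|_X\lesssim\|\jy^\ell G\|_X,\label{K1}\\
\|E^nK_nG\|_\Sigma\lesssim\|G\|_2 .\label{K2}
\end{gather}
If $G\in\mathcal C([0,S])$, then at each time
\begin{equation}\label{K3}
\|DK_nG\|_2+\|L(E^nK_nG)-E^nG\|_{H^2}\lesssim\|G\|_X+\|DG\|_2 .
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1: notation.} Let $R$ range over $\{2,4,8,\dots\}$, and set $\chi_R(y)=\chi(y/R)-\chi(2y/R)$. Then $\chi+\sum_R\chi_R=1$, and $\chi_R$ is supported in $\mathcal A_R=\{R/2\le|y|\le2R\}$. The annuli $\mathcal A_R'=\{R/4\le|y|\le4R\}$ have bounded overlap. For a smooth function $\psi$ supported in $|y|\le\frac12$, write $\psi_R=R^2\psi(R\,\cdot)$.

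We denote by $\Op_k(G)$ any finite sum of terms $\gamma_R\cdot(\psi_R*G)$ of the following kind. The function $\psi$ does not depend on $R$. The function $\gamma_R$ does not depend on $s$, is supported in $\mathcal A_R$, and satisfies $|\nabla^j\gamma_R|\lesssim_jR^{-k-j}$. If $G$ is a tensor, the terms may involve any of its components.

An $\Op_{k+1}(G)$ is an $\Op_k(G)$. Multiplication by $y$ lowers $k$ by $1$, and multiplication by $|y|^{-2}$ raises it by $2$. Moreover
\begin{gather}
\nabla\Op_k(G)=\Op_{k+1}(G)+\Op_k(\nabla G),\qquad \Op_k(\nabla G)=\Op_{k-1}(G),\label{rule1}\\
D\,\Op_k(G)=\Op_k(G)+\Op_k(DG).\label{rule2}
\end{gather}
The last rule follows from $D(\psi_R*G)=\psi_R*DG+\frac12(\operatorname{div}(y\psi))_R*G$. By \eqref{rule1}, a derivative costs at most a factor $R$, and the same is true of a weight $y$ or a derivative of $E^n$. So Young's inequality gives
\begin{equation}\label{rule3}
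\|\Op_k(G)\|_p\lesssim R^{-k}\|G\|_{L^p(\mathcal A_R')},\qquad \|E^n\Op_k(G)\|_\Sigma\lesssim R^{2-k}\|G\|_{L^2(\mathcal A_R')}.
\end{equation}
We call \emph{admissible} any expression of the form
\[ \Op_4(G)+\Op_3(\nabla G)+\Op_2(\nabla^2G)+\Op_2(DG). \]
If $\mathcal E_R$ is admissible, then \eqref{rule3} and the bounded overlap give
\begin{equation}\label{adm}
\Big\|E^n\sum_R\mathcal E_R\Big\|_{H^2}\lesssim\|G\|_X+\|DG\|_2 .
\end{equation}

\emph{Step 2: construction.} Fix a smooth radial $\kappa$, supported in $|y|\le\frac12$, with $\int\kappa=1$. Define
\[ \beta_R=-\frac{\chi_R}{c_n|y|^2},\qquad b_R=\beta_R\,(\kappa_R*G)=\Op_2(G), \]
\[ e_R=in(y\cdot\nabla b_R+b_R)+i\big(Db_R-\beta_R\,(\kappa_R*DG)\big)=\Op_2(G)+\Op_1(\nabla G). \]
The time derivatives cancel in $e_R$. Set
\[ \tilde b_R=\frac{e_R}{c_n|y|^2}=\Op_4(G)+\Op_3(\nabla G),\qquad K_nG=\sum_R(b_R+\tilde b_R). \]
By \eqref{rule1}, $b_R+\tilde b_R=\Op_2(G)$, and its $j$-th derivatives are of the form $\sum_{k\le j}\Op_{2+j-k}(\nabla^kG)$. Together with \eqref{rule3} and \eqref{equiv}, this gives \eqref{K1} and \eqref{K2}. The bound on $DK_nG$ follows from \eqref{rule2}.

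\emph{Step 3: the error.} By lemma \ref{lem-identity} and the definitions,
\[ E^{-n}L\big(E^n(b_R+\tilde b_R)\big)=\chi_R\,(\kappa_R*G)+i\beta_R\,(\kappa_R*DG)+\Delta b_R+\mathcal T_n\tilde b_R . \]
The last three terms are admissible. This is clear for the first of them. The rules also give
\begin{align*}
\Delta b_R,\quad y\cdot\nabla\tilde b_R+\tilde b_R&=\Op_4(G)+\Op_3(\nabla G)+\Op_2(\nabla^2G),\\
\Delta\tilde b_R&=\Op_6(G)+\Op_5(\nabla G)+\Op_4(\nabla^2G)+\Op_3(\nabla^3G),\\
D\tilde b_R&=\Op_4(G)+\Op_4(DG)+\Op_3(\nabla G)+\Op_3(D\nabla G).
\end{align*}
Here $\Op_3(\nabla^3G)=\Op_2(\nabla^2G)$. Since $D\nabla G=\nabla DG-\frac12\nabla G$, also $\Op_3(D\nabla G)=\Op_2(DG)+\Op_3(\nabla G)$. Summing over $R$, we obtain
\[ L(E^nK_nG)-E^nG=-E^n\chi G+E^n\sum_R\chi_R\,(\kappa_R*G-G)+E^n\sum_R\mathcal E_R \]
with $\mathcal E_R$ admissible.

The first term is the region removed around the resonance, and $\|E^n\chi G\|_{H^2}\lesssim\|G\|_X$. For the second one, $\int\kappa=1$ and $\int y\kappa=0$, so Taylor's formula gives
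\[ \|\nabla^j(\kappa_R*G-G)\|_{L^2(\mathcal A_R)}\lesssim R^{j-2}\|\nabla^2G\|_{L^2(\mathcal A_R')},\qquad j=0,1,2 . \]
As $|\nabla^k(E^n\chi_R)|\lesssim R^k$, this term is $O(\|\nabla^2G\|_2)$ in $H^2$. The third term is bounded by \eqref{adm}.
\end{proof}

\subsection{Proof of the weighted estimate}\label{sec-nf}

Let $\mathcal I_2=\{1,-3\}$, $\mathcal I_3=\{2,-2,-4\}$ and $\mathcal I=\mathcal I_2\cup\mathcal I_3$. Given $v$, define successively
\begin{gather*}
G_1=\lambda'v^2,\qquad G_{-3}=\mu'\overline v^2,\qquad B_n=K_nG_n\quad(n\in\mathcal I_2),\\
G_2=2\lambda'vB_1,\qquad G_{-2}=2\lambda'vB_{-3},\qquad G_{-4}=2\mu'\overline{vB_1},\qquad G_0=2\mu'\overline{vB_{-3}},\\
B_n=K_nG_n\quad(n\in\mathcal I_3),\qquad \mathcal B(v)=\sum_{n\in\mathcal I}E^nB_n .
\end{gather*}
The $G_n$ are the amplitudes of the quadratic and cubic terms obtained by inserting $v+\mathcal B(v)$ in \eqref{eqw}. The resonant index $n=-1$ does not occur among them. The resonant index $n=0$ occurs, but $G_0$ does not oscillate and needs no correction.

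In what follows $\delta>0$ is small, and implicit constants do not depend on $\delta$ or $S$.

\begin{Prop}\label{prop-weighted}
Let $w\in\mathcal C([0,S])$ solve \eqref{eqw}, with $\|w(s)\|_\infty\le\delta/2$ for all $s$. There is $v\in\mathcal C([0,S])$ such that
\[ w=v+\mathcal B(v),\qquad \tfrac12\|w\|_\infty\le\|v\|_\infty\le2\|w\|_\infty,\qquad \|v\|_\Sigma\lesssim\|w\|_\Sigma . \]
Set $\alpha=v(s,0)$, $h=\|v(s)\|_Y$ and $\rho=|\alpha|^2+\delta h$. Then, at each time,
\begin{equation}\label{weighted}
\|Lv\|_{H^2}+\sum_{n\in\mathcal I_2}\|\jy^2B_n\|_X+\sum_{n\in\mathcal I_3}\|\jy^4B_n\|_X\lesssim\rho .
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1: the change of unknown.} The map $\mathcal B$ is the sum of a quadratic and a cubic map over $\R$. By \eqref{K1}, if $\|v\|_\infty\le\delta$, its differential $\mathcal B'(v)$ has norm $O(\delta)\le\frac12$ on both $L^2$ and $L^\infty$. This differential depends continuously on $v\in L^\infty$ in operator norm.

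So $v\mapsto w-\mathcal B(v)$ is a contraction of $\{v\in L^2\cap L^\infty:\|v\|_\infty\le\delta\}$. Its fixed point satisfies $\frac12\|w\|_p\le\|v\|_p\le2\|w\|_p$ for $p=2,\infty$, and it is continuous in $s$ with values in $L^2\cap L^\infty$. By \eqref{K2}, $\mathcal B(v)$ is continuous with values in $\Sigma$, and $\|\mathcal B(v)\|_\Sigma\lesssim\|v\|_2$. Hence $v\in C([0,S];\Sigma)$ and $\|v\|_\Sigma\lesssim\|w\|_\Sigma$. Finally,
\[ w(s')-w(s)=\Big(1+\int_0^1\mathcal B'\big(rv(s')+(1-r)v(s)\big)\,dr\Big)\big(v(s')-v(s)\big). \]
The operator in parentheses is invertible on $L^2$ and continuous in $(s,s')$. So $v\in C^1([0,S];L^2)$. All the $G_n$ and $B_n$ then belong to $\mathcal C([0,S])$.

\emph{Step 2: the amplitudes.} Write $v=\alpha+(v-\alpha)$ and use \eqref{X1} and \eqref{X2}. For any bounded $G\in X$, we get
\begin{equation}\label{vprod}
\|v\|_X\lesssim|\alpha|+h,\qquad \|v^2\|_X\lesssim\rho,\qquad \|vG\|_X\lesssim\delta\|G\|_X+h\|G\|_\infty .
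\end{equation}
Applying \eqref{K1} and \eqref{vprod} in turn gives
\begin{align*}
\|\jy^2B_n\|_\infty&\lesssim\delta^2,& \|\jy^2B_n\|_X&\lesssim\rho&&(n\in\mathcal I_2),\\
\|\jy^2G_n\|_\infty&\lesssim\delta^3,& \|\jy^2G_n\|_X&\lesssim\rho&&(n\in\mathcal I_3\cup\{0\}),\\
\|\jy^4B_n\|_\infty&\lesssim\delta^3,& \|\jy^4B_n\|_X&\lesssim\rho&&(n\in\mathcal I_3).
\end{align*}
For $n\in\mathcal I_2$ we have $\|DG_n\|_2\lesssim\delta\|Dv\|_2$, so $\|DB_n\|_2\lesssim\rho+\delta\|Dv\|_2$ by \eqref{K3}. Leibniz's rule then bounds $DG_n$ for $n\in\mathcal I_3$. Altogether,
\begin{equation}\label{Gn}
\|G_n\|_X+\|DG_n\|_2\lesssim\rho+\delta\|Dv\|_2,\qquad n\in\mathcal I .
\end{equation}

\emph{Step 3: the equation for $v$.} Expanding the right-hand side of \eqref{eqw} gives
\[ Lv=G_0+\mathcal N-\sum_{n\in\mathcal I}\big(L(E^nK_nG_n)-E^nG_n\big). \]
Here $\mathcal N$ is a linear combination of terms $E^kvB_n$ with $n\in\mathcal I_3$, of terms $E^kB_nB_{n'}$ with $n,n'\in\mathcal I$, and of their conjugates. By step 2, \eqref{vprod} and \eqref{X2}, each of them has the form $E^k\jy^{-4}G$ with $\|G\|_X\lesssim\rho$. So \eqref{X3} gives $\|G_0\|_{H^2}+\|\mathcal N\|_{H^2}\lesssim\rho$. With \eqref{K3} and \eqref{Gn}, we conclude that
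\[ \|Lv\|_{H^2}\lesssim\rho+\delta\|Dv\|_2 . \]
Since $iDv=Lv-\Delta v$, we have $\|Dv\|_2\lesssim\|Lv\|_2+h$, and this quantity is finite. For small $\delta$ the term $\delta\|Lv\|_2$ is absorbed by the left-hand side, which proves \eqref{weighted}.
\end{proof}

\subsection{Proof of proposition \ref{prop-apriori}}

Let $S<S^*$, suppose that $\|w(s)\|_\infty\le\delta/2$ on $[0,S]$, and keep the notation of proposition \ref{prop-weighted}.

\paragraph{The mean} By \eqref{variables} and lemma \ref{lem-fresnel},
\[ a=\frac1{4\pi i}\int Ew\,dy=\alpha+\frac1{4\pi i}\Big(I_1(v-\alpha)+\sum_{n\in\mathcal I}I_{n+1}(B_n)\Big). \]
As $-1\notin\mathcal I$, lemma \ref{lem-fresnel}, \eqref{X1} and \eqref{weighted} give
\begin{equation}\label{aalpha}
|a-\alpha|\lesssim h+\rho\lesssim h+|\alpha|^2 .
\end{equation}
Since $|\alpha|\le\delta$ is small, this implies $|\alpha|\lesssim|a|+h$. Multiplying by $|\alpha|$ and using Young's inequality, we get $|\alpha|^2\lesssim|a|^2+\delta h$. Hence
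\begin{equation}\label{rhoa}
\rho\lesssim|a|^2+\delta h .
\end{equation}

\paragraph{The bootstrap} We have $\|v(0)\|_{H^2}\lesssim\|u_0\|_\Sigma$. By lemma \ref{lem-linear}, \eqref{weighted} and \eqref{rhoa},
\[ h(s)\le W(s):=Ce^{-s/4}\|u_0\|_\Sigma+C\int_0^se^{-(s-s')/4}\big(|a|^2+\delta h\big)\,ds'. \]
Fix $\delta$ so small that $C\delta\le\frac1{20}$. Then $W'\le-\frac15W+C|a|^2$, and therefore
\begin{equation}\label{hm}
h\lesssim m,\qquad \rho\lesssim m+|a|^2 .
\end{equation}
Since $\int_0^sm\le5\Lambda(s)$, the first estimate of lemma \ref{lem-linear} gives
\[ \|w(s)\|_\infty\le2\|v(s)\|_\infty\lesssim\Lambda(s). \]
Choose $\delta_0$ much smaller than $\delta$. By continuity, the assumption $\|w\|_\infty\le\delta/2$ then holds on every interval $[0,S]$ with $S<S^*$ and $\Lambda(S)\le\delta_0$.

Estimate \eqref{AP1} follows, using \eqref{aalpha} and $m\le\Lambda$ for the bound on $a$. To obtain \eqref{AP2}, write $w-a=(v-\alpha)+(\alpha-a)+\mathcal B(v)$, and use \eqref{X1}, \eqref{X3}, \eqref{weighted}, \eqref{aalpha} and \eqref{hm}.

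\paragraph{The differential equation} Evaluating Duhamel's formula for \eqref{NLS} at frequency zero shows that $a$ is $C^1$ and that
\[ a'=-i(1+t)\int\big(\lambda u^2+\mu\overline u^2\big)\,dx=\frac{i}{16\pi^2}\big(\lambda Q+\mu\overline Q\big),\qquad Q=\int E^2w^2\,dy . \]
Insert $w=v+\mathcal B(v)$ and use $I_2(1)=2\pi i$:
\begin{align*}
Q=2\pi i\alpha^2&+I_2\big((v-\alpha)(v+\alpha)\big)+2\sum_{n\in\mathcal I_2}I_{n+2}(vB_n)\\
&+2\sum_{n\in\mathcal I_3}\int E^{n+2}vB_n\,dy+\int E^2\mathcal B(v)^2\,dy .
\end{align*}
Since $n+2\neq0$ for $n\in\mathcal I_2$, lemma \ref{lem-fresnel} bounds the second and third terms by a constant times $(|\alpha|+h)(h+\rho)$. For the fourth term no oscillation is needed:
\[ \int|v||B_n|\,dy\le\|\jy^{-2}v\|_2\,\|\jy^2B_n\|_2\lesssim(|\alpha|+h)\rho,\qquad n\in\mathcal I_3 . \]
For the last one, \eqref{weighted} gives $\|\mathcal B(v)\|_2\lesssim\rho$, and $\rho\lesssim|\alpha|+h$. With \eqref{aalpha} and \eqref{hm}, we obtain
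\[ |Q-2\pi ia^2|\lesssim(m+|a|)(m+|a|^2). \]
Replacing $Q$ by $2\pi ia^2$ in the formula for $a'$ gives exactly $q(a)$. This proves \eqref{AP3}.

\paragraph{Global existence and scattering} Suppose $\Lambda\le\delta_0$ on $[0,S^*)$. Then $\|u(t)\|_\infty$ is bounded by \eqref{AP1}, so $T^*=\infty$. Set $\tilde u(t,x)=E(y)v(s,y)/(4\pi i(1+t))$. By \eqref{conj} and \eqref{weighted},
\[ \|u(t)-\tilde u(t)\|_2\lesssim(1+t)^{-1/2}\rho(s),\qquad \|(i\partial_t+\Delta)\tilde u(t)\|_2\lesssim(1+t)^{-3/2}\rho(s). \]
Since $\rho$ is bounded, $e^{-it\Delta}\tilde u(t)$ has a limit $u_+$ in $L^2$. Integrating the second bound from $t$ to $\infty$ and using \eqref{hm} gives \eqref{AP4}. \qed

\end{document}
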